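\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^{n-1}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Lip}{\operatorname{Lip}}

\title[Entire Solutions and Uniqueness of Blow-ups]{Classification of Entire Solutions and Uniqueness of Blow-ups for Infinity Laplace Equations with Strong Absorption}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35J94; Secondary 35R35, 35B08, 35B65}
\keywords{Infinity Laplacian, dead core, entire solutions, uniqueness of blow-ups, optimal regularity}

\begin{document}

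\begin{abstract}
We classify all nonnegative entire viscosity solutions of
\[
\Delta_\infty u=\lambda u^m,\qquad \lambda>0,\quad 0<m<3,
\]
in every dimension and without any growth assumption. They are convex, and they are in one-to-one correspondence with the lower semicontinuous functions $\Sph\to\R\cup\{+\infty\}$. We deduce that every local solution has a unique, homogeneous blow-up at every free boundary point, also when $\lambda$ is a positive H\"older continuous function. The possible blow-ups correspond exactly to the nonempty closed subsets of the sphere. We also prove that semiconvex supersolutions of $\Delta_\infty u\le C$ are of class $C^{1,1/3}$ in every dimension. In particular, all entire solutions and all blow-ups have the optimal regularity conjectured for the infinity Laplacian.
\end{abstract}

\maketitle

\section{Introduction and main results}

This paper is about the fine structure of free boundaries for the operator
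\[
\Delta_\infty u:=\langle D^2u\,Du,Du\rangle .
\]
We study nonnegative viscosity solutions of
\begin{equation}\label{eq:main}
\Delta_\infty u=\lambda u^m\qquad\text{in }\Omega,
\end{equation}
where $\Omega\subset\R^n$ is open, $n\ge2$, $\lambda>0$ and $0<m<3$. The set $\{u=0\}$ is the dead core, and $\Gamma(u):=\partial\{u>0\}\cap\Omega$ is the free boundary. Throughout, we write
\begin{equation}\label{eq:v}
u=\tau v^\beta,\qquad \beta:=\frac4{3-m},\qquad
\tau:=\left(\frac{\lambda}{\beta^3(\beta-1)}\right)^{\frac1{3-m}},
\end{equation}
so that $v=(x\cdot e)_+$ gives a solution for each unit vector $e$.

The operator was introduced by Aronsson \cite{Ar}. Uniqueness for the Dirichlet problem is due to Jensen \cite{Je}, and to Lu and Wang \cite{LW} for right-hand sides of a strict sign. Infinity harmonic functions are conjectured to be $C^{1,1/3}$. In the plane, Savin \cite{Sa} proved $C^1$ regularity, Evans and Savin \cite{ESa} proved $C^{1,\alpha}$ regularity, and a recent preprint of Xu \cite{Xu} reaches $\alpha=1/3$. For $n\ge3$, Evans and Smart \cite{ESm} proved differentiability, and the preprint \cite{OA} gives $C^{1,\alpha}$ estimates with an exponent that is not explicit.

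The study of \eqref{eq:main} was begun by Ara\'ujo, Leit\~ao and Teixeira \cite{ALT}. They showed that solutions leave the free boundary at the rate $r^\beta$ and that the free boundary is porous. They also proved Liouville theorems, by which entire solutions of sufficiently slow growth vanish. Other reaction terms were treated in \cite{DT,CJ1}. Recently, Chen and Jiang \cite{CJ} observed that the upper and lower growth bounds hold with the same constant $\tau$. They deduced that $\Gamma(u)$ has interior tangent balls and locally finite $\mathcal H^{n-1}$ measure, and that the positive phase has lower density at least $1/2$.

These results control the size of a solution near the free boundary, but not its shape. To describe the shape, one has to find the entire solutions, decide which of them are blow-ups, and decide whether a blow-up depends on the sequence of scales. For the classical obstacle problem, the convexity of entire solutions and the uniqueness of blow-ups are central parts of Caffarelli's theory \cite{Ca}, and the classification of entire solutions was completed by Eberle, Figalli and Weiss \cite{EFW}. Those proofs use potential theory and integral monotonicity formulas, which have no known counterpart for $\Delta_\infty$.

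We answer the three questions for \eqref{eq:main} in all dimensions. By an \emph{entire solution} we mean a nonnegative viscosity solution in $\R^n$.

\begin{theorem}[Classification of entire solutions]\label{thm:class}
For every entire solution $u=\tau v^\beta$ of \eqref{eq:main}, the limit
\[
b_v(e):=\lim_{t\to\infty}\bigl(t-v(te)\bigr)\in\R\cup\{+\infty\}
\]
exists for all $e\in\Sph$. The map $u\mapsto b_v$ is a bijection from the set of entire solutions onto the set of lower semicontinuous functions $\Sph\to\R\cup\{+\infty\}$. For two entire solutions, $v\le w$ if and only if $b_v\ge b_w$. Moreover, for every entire solution:
\begin{enumerate}
\item[(i)] $v$ is convex and $1$-Lipschitz;
\item[(ii)] $\{u=0\}=\{x: x\cdot e\le b_v(e)\text{ for all }e\in\Sph\}$;
\item[(iii)] $u\in C^{1,1/3}_{\rm loc}(\R^n)$.
\end{enumerate}
The exponent $1/3$ is optimal for every $m$ and $n$.
\end{theorem}

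In particular, the dead cores of entire solutions are exactly the closed convex sets. The parametrization resembles that of entire spacelike hypersurfaces of constant mean curvature in Minkowski space by Bonsante, Seppi and Smillie \cite{BSS}.

For a closed set $N\subset\Sph$, let $\tau V_N^\beta$ be the entire solution with $b=0$ on $N$ and $b=+\infty$ elsewhere. Replacing $v$ by $v(r\,\cdot)/r$ replaces $b_v$ by $b_v/r$, so these are exactly the $\beta$-homogeneous solutions. The dead core of $V_N$ is the polar cone
\[
N^\circ:=\{x: x\cdot e\le0\text{ for all }e\in N\}.
\]

\begin{theorem}[Uniqueness and classification of blow-ups]\label{thm:blow}
Let $u\ge0$ be continuous near $z\in\partial\{u>0\}$. Suppose that, in the viscosity sense,
\begin{equation}\label{eq:pert}
\bigl(1-\omega(|x-z|)\bigr)\lambda u^m\le\Delta_\infty u\le\bigl(1+\omega(|x-z|)\bigr)\lambda u^m,
\end{equation}
where $\omega\ge0$ is continuous, nondecreasing, and $\int_0^1\sqrt{\omega(r)}\,\frac{dr}r<\infty$. Then there is a nonempty closed set $N_z\subset\Sph$ such that
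\[
\frac{u(z+rx)}{r^\beta}\longrightarrow\tau V_{N_z}(x)^\beta
\qquad\text{locally uniformly in }\R^n\text{ as }r\to0^+.
\]
If $\omega\equiv0$, then $N_z=\{e: u(z+te)=\tau t^\beta\text{ for all small }t>0\}$.
\end{theorem}

Every nonempty closed set $N$ occurs, as $u=\tau V_N^\beta$ shows. Uniqueness can fail if we only assume $\omega(r)\to0$; see Remark~\ref{rem:spiral}.

\begin{corollary}[Structure of the free boundary]\label{cor:fb}
Let $u\ge0$ solve $\Delta_\infty u=\lambda(x)u^m$ in $\Omega$, with $\lambda$ positive and locally H\"older continuous.
\begin{enumerate}
\item[(i)] At every $z\in\Gamma(u)$,
\[
\lim_{r\to0^+}\frac{\mathcal L^n(B_r(z)\cap\{u>0\})}{\mathcal L^n(B_r(z))}
=1-\frac{\mathcal L^n(N_z^\circ\cap B_1)}{\mathcal L^n(B_1)} .
\]
This limit equals $1/2$ if and only if $N_z$ is a single point.
\item[(ii)] For $1\le k\le n$, the set $\{z\in\Gamma(u):\dim\operatorname{span}N_z\ge k\}$ is covered by countably many $(n-k)$-dimensional Lipschitz graphs. Hence, outside a countably $(n-2)$-rectifiable set, $V_{N_z}$ is $(x\cdot e)_+$ or $|x\cdot e|$ for some $e\in\Sph$.
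\end{enumerate}
\end{corollary}

Part (iii) of Theorem~\ref{thm:class} follows from an estimate which holds for all supersolutions and whose constants do not depend on $n$.

\begin{theorem}[Sharp regularity from a one-sided bound]\label{thm:reg}
Let $K>0$, and let $u\in C(B_1)$ satisfy $\Delta_\infty u\le K^3$ in the viscosity sense. Suppose that $|p|\le K$ and
$u(x)\ge u(0)+p\cdot x-K|x|^2$ in $B_1$. Then
\[
u(x)\le u(0)+p\cdot x+400K|x|^{4/3}\qquad\text{in }B_{1/3}.
\]
Consequently, every locally semiconvex viscosity supersolution of $\Delta_\infty u\le C$ belongs to $C^{1,1/3}_{\rm loc}$.
\end{theorem}

For semiconvex solutions, $C^1$ regularity was proved by Crasta and Fragal\`a \cite{CF}. Two further applications, to their problem and to the infinity obstacle problem, are given in Remark~\ref{rem:appl}.

The main step of the paper is a comparison principle in which the boundary data are the values $b_v(e)$. The difficulty is that $b_v=b_w$ only says that $v-w\to0$ along certain rays, with no rate, whereas the equation is monotone in $u$ and not in $v$. We obtain a rate at the points where the quantity $P=v^{4(\beta-1)}(1-|Dv|^4)$ is bounded. On the remaining set we replace $v$ by a solution of the first order equation $P=\text{const}$. This adapts the patching method of Crandall, Gunnarsson and Wang \cite{CGW}. A function analogous to $P$ was used in \cite{CF}.

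\subsection*{Organization of the paper}
Section~2 collects the known facts we use and proves a monotonicity property of $P$. Section~3 proves the comparison principle at infinity, and Section~4 proves Theorem~\ref{thm:reg}. Entire solutions are classified in Section~5, and blow-ups are treated in Section~6. Section~5 uses Section~4 only for Theorem~\ref{thm:class}(iii). Section~7 lists what remains open.

\section{Preliminary Results}

\begin{definition}[Viscosity solution]
A nonnegative $u\in C(\Omega)$ is a subsolution of \eqref{eq:main} if $\Delta_\infty\varphi(x)\ge\lambda u(x)^m$ whenever $\varphi\in C^2$ touches $u$ from above at $x$. It is a supersolution if the reverse inequality holds whenever $\varphi$ touches $u$ from below. It is a solution if it is both. We call $v\ge0$ a subsolution, supersolution or solution when $u=\tau v^\beta$ is one.
\end{definition}

In $\{v>0\}$, equation \eqref{eq:main} is equivalent to
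\begin{equation}\label{eq:veq}
v\,\Delta_\infty v=(\beta-1)\bigl(1-|Dv|^4\bigr),
\end{equation}
with ``$\ge$'' for subsolutions and ``$\le$'' for supersolutions. If $v$ is locally Lipschitz, there is nothing to check on $\{v=0\}$, since $Du=0$ there. Sub- and supersolutions are stable under locally uniform limits.

\begin{lemma}[{Comparison and existence \cite[Section~3]{ALT}}]\label{lem:alt}
Let $D$ be a bounded domain. If $v,w\in C(\overline D)$ are a subsolution and a supersolution in $D$, and $v\le w$ on $\partial D$, then $v\le w$ in $D$. In a ball, the Dirichlet problem with continuous nonnegative data has a nonnegative solution.
\end{lemma}

The next lemma is the barrier argument of \cite[Theorem~3.1]{CJ}.

\begin{lemma}[Lipschitz bound]\label{lem:lip}
If $v$ is a supersolution in $B_R(y)$, then
\[
v(x)\ge\min\{v(y),R\}-|x-y|\qquad\text{in }B_R(y).
\]
In particular, supersolutions in $\R^n$ are $1$-Lipschitz.
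\end{lemma}

\begin{proof}
Let $0<r<\min\{v(y),R\}$. The function $r-|x-y|$ is a solution in $B_r(y)\setminus\overline{B_\varepsilon(y)}$. For small $\varepsilon$ it lies below $v$ on the boundary of this annulus. Apply Lemma~\ref{lem:alt} and let $r$ increase.
\end{proof}

\subsection*{Radial profiles}
Set
\[
a:=4(\beta-1)=(1+m)\beta .
\]
Since $m>0$, we have $a>\beta>4/3$. For $t\ge\kappa>0$, define
\begin{gather*}
\sigma_\kappa(t):=\bigl(1-(\kappa/t)^a\bigr)^{1/4},\qquad
\Lambda_\kappa(t):=\int_\kappa^t\frac{ds}{\sigma_\kappa(s)},\\
\mathcal E_\kappa(t):=\int_t^\infty\Bigl(\frac1{\sigma_\kappa(s)}-1\Bigr)ds .
\end{gather*}
With $\theta:=1-\mathcal E_1(1)$, scaling gives
\begin{equation}\label{eq:Lam}
\Lambda_\kappa(t)=t-\theta\kappa-\mathcal E_\kappa(t),\qquad
0<\mathcal E_\kappa(t)\le C\kappa^at^{1-a},
\end{equation}
where $C=C(m)$.

We have $\theta>0$. Indeed, $\mathcal E_1(1)$ is strictly decreasing in $a$, and for $a=4/3$ it equals $\bigl[(s^{4/3}-1)^{3/4}-s\bigr]_1^\infty=1$. It follows that $\Lambda_1(s)<s<s\Lambda_1'(s)$ for $s>1$. Since $\Lambda_\kappa(t)=\kappa\Lambda_1(t/\kappa)$, this gives
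\begin{equation}\label{eq:Lamdec}
\Lambda_k(t)<\Lambda_\kappa(t)\qquad\text{for }\kappa<k\le t .
\end{equation}

Let $\Theta_\kappa:[0,\infty)\to[\kappa,\infty)$ be the inverse of $\Lambda_\kappa$. It is convex, it satisfies $\Theta_\kappa'=\sigma_\kappa(\Theta_\kappa)\in[0,1)$, and it solves \eqref{eq:veq} on $(0,\infty)$. For some $c_\kappa>0$,
\begin{equation}\label{eq:Theta}
\begin{aligned}
&\Theta_\kappa(r)-\kappa\sim c_\kappa r^{4/3}&&\text{as }r\to0,\\
&\Theta_\kappa(r)-r\ \text{ decreases to }\theta\kappa&&\text{as }r\to\infty .
\end{aligned}
\end{equation}
The function $\Theta_\kappa(|x-z|)$ is therefore an entire solution: at $z$ its gradient vanishes, and no $C^2$ function touches it from above.

\subsection*{A monotone quantity}
Let $v$ be a subsolution in $\Omega$ and let $v(x)>0$. For $0\le\rho<\dist(x,\partial\Omega)$, put
\[
\mu_x(\rho):=\max_{\overline{B_\rho(x)}}v,\qquad
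S(x):=\mu_x'(0),\qquad
P(x):=v(x)^a\bigl(1-S(x)^4\bigr).
\]
Here $\mu_x'$ always denotes the right derivative.

Since $\Delta_\infty u\ge0$, the following facts are standard; see \cite{CEG} and \cite[Section~4]{Cr}. The function $u$ is locally Lipschitz, its maximum over a ball is attained on the sphere, and $M(\rho):=\tau\mu_x(\rho)^\beta$ is convex. Also, $M'(0)=\lim_{r\to0}\Lip(u,B_r(x))$. Thus $S$ is well defined and
\begin{equation}\label{eq:S}
S(x)=\lim_{r\to0}\Lip\bigl(v,B_r(x)\bigr).
\end{equation}
In particular, $S$ is upper semicontinuous and $P$ is lower semicontinuous in $\{v>0\}$.

\begin{lemma}[Monotonicity]\label{lem:mono}
Let $v$ be a subsolution, $v(x)>0$ and $\mu=\mu_x$.
\begin{enumerate}
\item[(i)] $\mu$ is strictly increasing, and $\mu^a(1-\mu'^4)$ is nonincreasing.
\item[(ii)] If $\rho>0$ and $y$ maximizes $v$ on $\partial B_\rho(x)$, then $S(y)\ge\mu'(\rho-)$. Hence $P(y)\le P(x)$.
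\item[(iii)] If $v(x)\ge\kappa>0$ and $P(x)\le\kappa^a$, then
\begin{equation}\label{eq:ascent}
\Lambda_\kappa(\mu(\rho))\ge\Lambda_\kappa(v(x))+\rho .
\end{equation}
\item[(iv)] $\mu(\rho)\ge\Theta_{v(x)}(\rho)\ge\rho+\theta v(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) If $\phi$ touches $M$ from above at $\rho>0$, then $\phi(|\cdot-x|)$ touches $u$ from above at a point of $\partial B_\rho(x)$. So $M'^2M''\ge\lambda M^m>0$ in the viscosity sense, and hence almost everywhere, because $M$ is convex. Thus $M'>0$ for $\rho>0$. The function $M'^4/4$ is nondecreasing, with derivative at least $\lambda M^mM'$ almost everywhere. Therefore
\[
\frac{M'^4}4-\frac{\lambda M^{m+1}}{m+1}=-\frac{\tau^4\beta^4}{4}\,\mu^a(1-\mu'^4)
\]
is nondecreasing.

(ii) If $y'\in[x,y]$ and $|y'-x|=\rho'$, then $v(y)-v(y')\ge\mu(\rho)-\mu(\rho')$. Now use \eqref{eq:S} and (i).

(iii) By (i), $\mu>\kappa$ and $\mu'\ge\sigma_\kappa(\mu)$ for $\rho>0$. Integrate.

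(iv) Take $\kappa=v(x)$ in (iii) and use \eqref{eq:Theta}.
\end{proof}

\section{Comparison at Infinity}

Let $v:\R^n\to[0,\infty)$ be $1$-Lipschitz. Then $t-v(te)$ is nondecreasing in $t$, and it is at least $t-|te-x|-v(x)$ for every $x$. Hence $b_v$ is well defined and
\begin{equation}\label{eq:b}
b_v(e)=\sup_{x\in\R^n}\bigl(x\cdot e-v(x)\bigr).
\end{equation}
In particular, $b_v$ is lower semicontinuous. For a function $b$ on the sphere, set
\[
b^*(x):=\sup_{e\in\Sph}\bigl(x\cdot e-b(e)\bigr).
\]

We claim that
\begin{equation}\label{eq:bus}
\ell:=\lim_{\rho\to\infty}\Bigl(\max_{\overline{B_\rho(x)}}v-\rho\Bigr)\le b_v^*(x)\le v(x).
\end{equation}
The limit exists by monotonicity, and the second inequality follows from \eqref{eq:b}. For the first, assume $\ell>-\infty$ and let $y_\rho$ be maximum points. Then $|y_\rho-x|\to\infty$, and $(y_\rho-x)/|y_\rho-x|$ tends to some $e$ along a sequence. For every $z$,
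\[
v(z)\ge\ell+|y_\rho-x|-|y_\rho-z|\longrightarrow\ell+(z-x)\cdot e .
\]
So $b_v(e)\le x\cdot e-\ell$, which proves \eqref{eq:bus}.

\begin{theorem}[Comparison at infinity]\label{thm:comp}
Let $v$ be a $1$-Lipschitz subsolution and $w$ a supersolution in $\R^n$. If $b_v^*\le w$, then $v\le w$.
\end{theorem}

The proof needs two lemmas. The first is a comparison principle under a much stronger condition at infinity.

\begin{lemma}\label{lem:unb}
Let $v$ be a subsolution and $w$ a supersolution in $\R^n$. Suppose that for each $c>0$ we have $v^\beta-w^\beta\le c$ on $\{v=T\}$ for all large $T$. Then $v\le w$.
\end{lemma}

\begin{proof}
Let $u=\tau v^\beta$ and $U=\tau w^\beta$, and suppose that $u(x_0)-U(x_0)=3c>0$. Fix $T>v(x_0)$ such that $u-U\le c$ on $\{v=T\}$. Let $\psi(x)=\sqrt{1+|x-x_0|^2}-1$. For $\varepsilon,\eta\in(0,1)$, the function
\[
u(x)-U(y)-\frac{|x-y|^2}{2\varepsilon}-\eta\psi(x)
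\]
attains its maximum over $\{v\le T\}\times\R^n$ at some point $(x,y)$. There,
\[
u(x)-U(y)\ge3c,\qquad w(y)\le T,\qquad |x-y|^2\le2\varepsilon\tau T^\beta .
\]
Since $w$ is $1$-Lipschitz, we can fix $\varepsilon$, independently of $\eta$, so that these bounds imply $|U(x)-U(y)|\le c$. Then $u(x)-U(x)\ge2c$. So $v(x)<T$, and the maximum is interior.

Let $p=(x-y)/\varepsilon$. The theorem on sums \cite[Theorem~3.2]{CIL} gives symmetric matrices $X\le Y$, of norm at most $3/\varepsilon$, such that
\[
\bigl(p+\eta D\psi(x),X+\eta D^2\psi(x)\bigr)\in\overline J^{2,+}u(x),\qquad
(p,Y)\in\overline J^{2,-}U(y).
\]
Subtracting the two viscosity inequalities gives $u(x)^m-U(y)^m\le C\eta$, with $C$ independent of $\eta$. The left-hand side is at least
\[
\min_{0\le t\le\tau T^\beta}\bigl((t+3c)^m-t^m\bigr)>0 .
\]
This is a contradiction for small $\eta$.
\end{proof}

The second lemma lowers a subsolution, above the level $\kappa$ only, so that \eqref{eq:ascent} holds at every point above that level.

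\begin{lemma}[Patching]\label{lem:patch}
Let $v$ be a $1$-Lipschitz subsolution in $\R^n$ and let $\kappa>0$. There is a $1$-Lipschitz subsolution $\tilde v$ in $\R^n$ such that $\min\{v,\kappa\}\le\tilde v\le v$ and
\begin{equation}\label{eq:patch}
\Lambda_\kappa\Bigl(\max_{\overline{B_\rho(x)}}\tilde v\Bigr)\ge\Lambda_\kappa(\tilde v(x))+\rho
\qquad\text{whenever }\tilde v(x)>\kappa,\ \rho>0 .
\end{equation}
\end{lemma}

\begin{proof}
We omit the index $\kappa$ from $\sigma$, $\Lambda$ and $\Theta$. Fix $R>0$ and consider the bounded open set
\[
G:=\{x\in B_R: v(x)>0,\ P(x)>\kappa^a\}.
\]
In $G$ we have $v>\kappa$ and $S<\sigma(v)$. So $g:=\Lambda(v)$ is continuous on $\overline G$ and, by \eqref{eq:S}, locally $1$-Lipschitz in $G$. For $x\in G$, define
\[
\tilde g(x):=\sup_\gamma\bigl(g(y)-\operatorname{length}(\gamma)\bigr).
\]
Here $\gamma$ runs over the rectifiable paths from $x$ to a point $y\in\partial G$ which lie in $G$ except for the endpoint $y$. Then $\tilde g\le g$, and $\tilde g$ is $1$-Lipschitz on each segment contained in $G$. If $\overline{B_\rho(x)}\subset G$, every such path meets $\partial B_\rho(x)$, and therefore
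\begin{equation}\label{eq:dpp}
\max_{\overline{B_\rho(x)}}\tilde g=\tilde g(x)+\rho .
\end{equation}

\emph{Step 1: $\tilde g>0$ in $G$.}
Let $x_0\in G$ and $k:=v(x_0)>\kappa$. Given $x_j$, let $r_j=\frac12\dist(x_j,\partial G)$, and let $x_{j+1}$ maximize $v$ on $\partial B_{r_j}(x_j)$. By Lemma~\ref{lem:mono}, we have $v(x_j)\ge k$ and $P(x_j)\le P(x_0)\le k^a$, so that
\[
\Lambda_k(v(x_{j+1}))\ge\Lambda_k(v(x_j))+r_j .
\]
Since $v$ is bounded in $G$, we get $\sum r_j<\infty$, and $x_j$ converges to a point $y\in\partial G$. The polygonal path through the points $x_j$ has length at most $\Lambda_k(v(y))$. By \eqref{eq:Lamdec}, this is less than $g(y)$.

\emph{Step 2: the patched function.}
By Step 1 we may define
\[
v_R:=\Theta(\tilde g)\ \text{ in }G,\qquad v_R:=v\ \text{ in }\R^n\setminus G .
\]
Then $\min\{v,\kappa\}\le v_R\le v$. Let $x'\in G$ and $x\notin G$, and let $y$ be the first point of $\partial G$ on the segment from $x'$ to $x$. We have $\tilde g(x')\ge g(y)-|x'-y|$. The convexity of $\Theta$ then gives
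\begin{equation}\label{eq:edge}
v_R(x')\ge v(y)-\sigma(v(y))\,|x'-y| .
\end{equation}
Together with $v_R\le v$, this shows that $|v_R(x')-v_R(x)|\le|x'-x|$. A segment joining two points of $G$ either lies in $G$ or contains a point outside $G$. Hence $v_R$ is $1$-Lipschitz in $\R^n$.

\emph{Step 3: $v_R$ is a subsolution in $B_R$.}
It suffices to consider $x\in\overline G\cap B_R$. Write $k=v_R(x)\ge\kappa$ and $\nu(\rho)=\max_{\overline{B_\rho(x)}}v_R$, for small $\rho$.

If $x\in G$, then $\nu(\rho)=\Theta(\tilde g(x)+\rho)$ by \eqref{eq:dpp}, and $s:=\nu'(0)=\sigma(k)>0$.

If $x\in\partial G\cap B_R$, then $P(x)\le\kappa^a$. By Lemma~\ref{lem:mono}(ii), the maximum points of $v$ on $\partial B_\rho(x)$ lie outside $G$. Hence $\nu=\mu_x$, and $s:=\nu'(0)=S(x)\ge\sigma(k)$.

In both cases,
\begin{gather}
\nu^a(1-\nu'^4)\le k^a(1-s^4)\le\kappa^a,\label{eq:e1}\\
v_R(x')\ge k-(s+o(1))|x'-x|\qquad\text{as }x'\to x .\label{eq:e2}
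\end{gather}
In the first case, \eqref{eq:e2} holds because $\tilde g$ is $1$-Lipschitz near $x$. In the second, it follows from \eqref{eq:S} and \eqref{eq:edge}.

Let $\varphi\in C^2$ touch $v_R$ from above at $x$. Then \eqref{eq:e2} gives $|D\varphi(x)|\le s$, and $\nu'(0)=s$ gives $|D\varphi(x)|\ge s$. If $s=0$, we are in the second case and $\mu_x(\rho)\le k+C\rho^2$. This contradicts Lemma~\ref{lem:mono}(iv) and \eqref{eq:Theta}. So $s>0$, and
\[
\nu(\rho)\le\max_{\overline{B_\rho(x)}}\varphi
=k+s\rho+\frac{\Delta_\infty\varphi(x)}{2s^2}\rho^2+o(\rho^2).
\]
On the other hand, \eqref{eq:e1} gives $\nu'(\rho)^4\ge s^4+a(1-s^4)s\rho/k+o(\rho)$. Taking fourth roots and integrating,
\[
\nu(\rho)\ge k+s\rho+\frac{(\beta-1)(1-s^4)}{2ks^2}\rho^2+o(\rho^2).
\]
Thus $k\,\Delta_\infty\varphi(x)\ge(\beta-1)(1-s^4)$, which is the subsolution inequality for \eqref{eq:veq}.

\emph{Step 4: conclusion.}
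The function $P$ associated with $v_R$ is at most $\kappa^a$ in $B_R\cap\{v_R>0\}$. This holds by \eqref{eq:e1} on $\overline G$, and by the definition of $G$ elsewhere. By Lemma~\ref{lem:mono}(iii), $v_R$ satisfies \eqref{eq:patch} for $\rho<R-|x|$. We take for $\tilde v$ a locally uniform limit of $v_R$ along a sequence $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comp}]
Fix $\kappa>0$, let $\tilde v$ be as in Lemma~\ref{lem:patch}, and suppose that $\tilde v(x)=T>\kappa$. By \eqref{eq:patch}, \eqref{eq:Lam} and $\tilde v\le v$,
\[
\max_{\overline{B_\rho(x)}}v-\rho\ge T-C\kappa^aT^{1-a}\qquad\text{for all }\rho>0 .
\]
By \eqref{eq:bus} and the hypothesis, $w(x)\ge T-C\kappa^aT^{1-a}$. Hence
\[
\tilde v(x)^\beta-w(x)^\beta\le\beta T^{\beta-1}\bigl(T-w(x)\bigr)_+\le C\beta\kappa^aT^{\beta-a}.
\]
Since $a>\beta$, Lemma~\ref{lem:unb} applies, and $\min\{v,\kappa\}\le\tilde v\le w$. Now let $\kappa\to\infty$.
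\end{proof}

\section{Sharp Regularity Estimates}

When $p$ is small, the proof below is the usual growth argument at a minimum point. When $p$ is large, we work in a long thin region around the direction of $p$, as Evans and Savin do in \cite{ESa}.

\begin{proof}[Proof of Theorem~\ref{thm:reg}]
We may assume that $K=1$ and $u(0)=0$. We use the following direct consequence of the definition of a supersolution.

\smallskip
\noindent$(*)$ Let $\overline{B_R(y)}\subset B_1$, and let $\phi\in C[0,R]\cap C^2(0,R)$ satisfy $\phi'^2\phi''>1$. If $u(y)\ge\phi(0)$ and $u\ge\phi(R)$ on $\partial B_R(y)$, then $u\ge\phi(|\cdot-y|)$ in $B_R(y)$.
\smallskip

Fix $y$ with $0<r:=|y|<1/3$. Write $q:=|p|\le1$ and $E:=r^{4/3}$.

\emph{Case 1: $q\le18r^{1/3}$.}
On $\overline{B_{2r}(y)}$ we have $u\ge-3qr-9r^2\ge-63E$. The function
\[
\phi(\rho)=64(2r-\rho)^{4/3}-63E
\]
satisfies $\phi'^2\phi''>1$ and $\phi(r)=E>u(0)$. By $(*)$, we must have $u(y)<\phi(0)<100E$. Thus $u(y)\le p\cdot y+118E$.

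\emph{Case 2: $q>18r^{1/3}$.}
Let $e=p/q$ and $s=qr^{2/3}$. Then
\[
18r<s<\frac{q^3}{324},\qquad E=\frac{s^2}{q^2}=\frac{qr^2}{s},\qquad s^2\le E .
\]

We first find a point near $-se$ at which $u$ is small. On $[0,2s]$, let
\[
\phi(\rho)=qs-E-\Bigl(q-\frac Es\Bigr)\rho+\frac{\rho^2}{q^2}.
\]
We have $|\phi'|\ge q-5s/q^2\ge\frac9{10}q$ and $\phi''=2/q^2$, so $\phi'^2\phi''>1$. Also, $\phi(0)\le qs-s^2\le u(se)$, while $\phi(s)=E>u(0)$. By $(*)$, there is $z\in\partial B_{2s}(se)$ with
\begin{equation}\label{eq:z}
u(z)<\phi(2s)=-qs+5E .
\end{equation}
Since $|z|\le3s$, the lower bound on $u$ gives $z\cdot e\le-s+14E/q$. Hence
\[
|z+se|^2=4s^2+4s\,z\cdot e\le\frac{56sE}q=56r^2 .
\]

It follows that $y-z$ is within distance $9r\le s/2$ of $se$. Put $d=|y-z|$ and $\ell=(y-z)\cdot e$. Both lie in $[s/2,3s/2]$. Since $z\cdot e\ge-s$,
\[
d\le\ell+\frac{81r^2}{2\ell}\le y\cdot e+s+\frac{81r^2}s .
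\]
So \eqref{eq:z} yields $u(z)<p\cdot y-qd+86E$.

On $\partial B_{2d}(y)$ we have $|x|\le4s$, and therefore $u\ge p\cdot y-2qd-16E$. On $[0,2d]$, let
\[
\psi(\rho)=p\cdot y-q\rho-16E+102E\Bigl(2-\frac\rho d\Bigr)^2 .
\]
Then $\psi'^2\psi''\ge204q^2E/d^2>1$. Moreover, $u\ge\psi(2d)$ on $\partial B_{2d}(y)$, while $u(z)<\psi(d)$. By $(*)$,
\[
u(y)<\psi(0)=p\cdot y+392E .
\]
This proves the estimate.

Now let $u$ be a locally semiconvex supersolution. After rescaling, the estimate applies at each point $x$ of a compact set, with a subgradient $p_x$ and with uniform constants. Thus
\[
|u(y)-u(x)-p_x\cdot(y-x)|\le C|y-x|^{4/3}
\]
for $y$ near $x$, and $p_x=Du(x)$. Comparing the expansions at two nearby points $x,x'$ on the ball $B_{|x-x'|}(x)$ gives $|p_x-p_{x'}|\le C'|x-x'|^{1/3}$.
\end{proof}

\begin{remark}\label{rem:appl}
(a) Let $\Omega$ be a bounded convex domain with an interior sphere condition. Crasta and Fragal\`a \cite{CF} proved that the solution of $-\Delta_\infty u=1$ in $\Omega$, $u=0$ on $\partial\Omega$, is locally semiconcave and $C^1$. Theorem~\ref{thm:reg}, applied to $-u$, shows that $u\in C^{1,1/3}_{\rm loc}(\Omega)$ in every dimension.

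(b) Let $u$ solve the infinity obstacle problem with an obstacle $\Psi\in C^{1,1}$, so that $u\ge\Psi$ and $\Delta_\infty u\le0$. Theorem~\ref{thm:reg} gives $0\le u-\Psi\le C|x-x_0|^{4/3}$ near every interior contact point $x_0$. Rossi, Teixeira and Urbano \cite{RTU} obtained this growth for the zero obstacle problem with a source term. Their result covers a general obstacle under the extra assumption that $\Delta_\infty(u-\Psi)$ is bounded.
\end{remark}

\section{Classification of Entire Solutions}

The next lemma follows the idea of Alvarez, Lasry and Lions \cite{ALL}.

\begin{lemma}\label{lem:mid}
If $v$ is a supersolution in $\R^n$, then so is
\[
w(x):=\inf_{h\in\R^n}\tfrac12\bigl(v(x+h)+v(x-h)\bigr).
\]
\end{lemma}

\begin{proof}
Both $v$ and $w$ are $1$-Lipschitz. Let $\varphi\in C^2$ touch $w$ from below at $x_0$, where $w(x_0)>0$, and set $q=D\varphi(x_0)$. Take a minimizing sequence $h_j$ for $w(x_0)$. The values $v(x_0\pm h_j)$ are bounded. So, along a subsequence, $v(\cdot\pm h_j)$ converge locally uniformly to supersolutions $v_\pm$. With $k_\pm=v_\pm(x_0)$, we have $k_++k_-=2w(x_0)$, and
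\[
\tfrac12v_+(y)+\tfrac12v_-(z)-\varphi\bigl(\tfrac{y+z}2\bigr)
\]
has a local minimum at $(x_0,x_0)$.

Let $A$ be the Hessian of $\varphi(\frac{y+z}2)$ at this point. For each $\varepsilon>0$, the theorem on sums gives $(q,Y_\pm)\in\overline J^{2,-}v_\pm(x_0)$ with
\[
\tfrac12\operatorname{diag}(Y_+,Y_-)\ge A-\varepsilon A^2 .
\]
We have $k_\pm^2\langle Y_\pm q,q\rangle\le k_\pm(\beta-1)(1-|q|^4)$. This follows from \eqref{eq:veq} if $k_\pm>0$, and it is trivial if $k_\pm=0$. Evaluate the matrix inequality on the vector $(k_+q,k_-q)$ and let $\varepsilon\to0$. We obtain
\[
w(x_0)^2\Delta_\infty\varphi(x_0)\le w(x_0)(\beta-1)(1-|q|^4).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
Entire solutions $v$ are $1$-Lipschitz by Lemma~\ref{lem:lip}. So $b_v$ exists and is lower semicontinuous, by \eqref{eq:b}.

\emph{Order and injectivity.}
Clearly $v\le w$ implies $b_v\ge b_w$. Conversely, if $b_v\ge b_w$, then $b_v^*\le b_w^*\le w$, and Theorem~\ref{thm:comp} gives $v\le w$.

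\emph{Surjectivity.}
Let $b:\Sph\to\R\cup\{+\infty\}$ be lower semicontinuous. If $b\equiv+\infty$, take $v=0$. Otherwise $b^*$ is finite and $1$-Lipschitz, since $b$ is bounded below.

By \eqref{eq:Theta}, the solution $W=\Theta_\kappa(|\cdot-z|)$ has $b_W(e)=z\cdot e-\theta\kappa$. Let $\mathcal W$ be the family of those $W$ for which $b_W\le b$. Given $e_0\in\Sph$ and a real number $c<b(e_0)$, choose $z=te_0$ and $\kappa=(t-c)/\theta$ with $t$ large. Then
\[
b_W(e)=c-t(1-e\cdot e_0).
\]
Since $b$ is bounded below and $b>c$ near $e_0$, we have $W\in\mathcal W$ for large $t$. Therefore $\sup_{W\in\mathcal W}b_W=b$.

Each $W\in\mathcal W$ satisfies $W\ge(b^*)_+$. Let $v_R$ solve the Dirichlet problem in $B_R$ with data $(b^*)_+$. Comparison with the solutions $(x\cdot e-b(e))_+$ and $W$ gives
\[
(b^*)_+\le v_R\le W\qquad\text{for all }W\in\mathcal W .
\]
By Lemma~\ref{lem:lip}, $v_R$ is $1$-Lipschitz on any given compact set once $R$ is large. So a subsequence converges to an entire solution $v$ with the same bounds. These bounds give $b\ge b_v\ge\sup_{\mathcal W}b_W=b$.

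\emph{Properties (i)--(iii).}
Let $v$ be an entire solution and let $w$ be as in Lemma~\ref{lem:mid}. The function $b_v^*$ is a supremum of affine functions lying below $v$, so $b_v^*\le w$. Theorem~\ref{thm:comp} gives $v\le w$. Thus $v$ is midpoint convex, which proves (i).

By Lemma~\ref{lem:mono}(iv) and \eqref{eq:bus},
\[
\theta v\le(b_v^*)_+\le v ,
\]
which proves (ii). Finally, $u=\tau v^\beta$ is convex, so Theorem~\ref{thm:reg} gives (iii). By \eqref{eq:Theta}, the entire solution $\tau\Theta_1(|x|)^\beta$ is not $C^{1,\alpha}$ at the origin for any $\alpha>1/3$.
\end{proof}

\section{Blow-ups and Geometric Consequences}

Assume the hypotheses of Theorem~\ref{thm:blow} with $z=0$, and define $v$ by \eqref{eq:v}. Fix $r_*>0$ such that \eqref{eq:pert} holds in $B_{16r_*}$ and $\omega(16r_*)\le1/250$. For $r\le16r_*$, the function $(1+\omega(r))^{-1/4}v$ is a supersolution in $B_r$, and $(1-\omega(r))^{-1/4}v$ is a subsolution there.

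Let $r\le4r_*$ and $y\in\overline{B_r}$. Apply Lemma~\ref{lem:lip} to $(1+\omega(4r))^{-1/4}v$ in $B_{3r}(y)$. The choice $x=0$ shows that the value of this function at $y$ is at most $r$. The same lemma then gives
\begin{equation}\label{eq:liploc}
\Lip(v,\overline{B_r})\le1+\omega(4r).
\end{equation}

Next let $v(x)>0$, $\overline{B_\rho(x)}\subset B_r$ and $\mu=\mu_x$. Set $\delta(x):=(1-S(x)^4)_+$. By Lemma~\ref{lem:mono}(iv),
\begin{equation}\label{eq:nondeg}
\mu(\rho)\ge(1-\omega(r))\rho .
\end{equation}
By Lemma~\ref{lem:mono}(i), $\mu^a(1-\omega(r)-\mu'^4)$ is nonincreasing. So for $0\le\rho_0<\rho$,
\begin{equation}\label{eq:decay}
1-\mu'(\rho)^4\le\omega(r)+\Bigl(\frac{\mu(\rho_0)}{\mu(\rho)}\Bigr)^a\bigl(1-\mu'(\rho_0)^4\bigr)_+ .
\end{equation}
By Lemma~\ref{lem:mono}(ii), the right-hand side also bounds $\delta(y)$ at each maximum point $y$ of $v$ on $\partial B_\rho(x)$.

The next lemma shows that a direction of almost maximal growth persists at all larger scales. Let
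\[
I(r):=\int_0^{16r}\sqrt{\omega(t)}\,\frac{dt}t .
\]

\begin{lemma}[Persistence of directions]\label{lem:pers}
Let $0<\eta\le1/50$ and $r_0>0$. Suppose that
\[
|x_0|\le r_0,\qquad v(x_0)\ge(1-\eta)r_0,\qquad\delta(x_0)\le\eta .
\]
Then, as long as $r_j:=2^jr_0\le r_*$, there are points $x_j\in\overline{B_{r_j}}$ with
\[
\Bigl(1-\frac{v(x_j)}{r_j}\Bigr)_++\Bigl|\frac{x_j}{r_j}-\frac{x_0}{r_0}\Bigr|
\le C\bigl(\sqrt\eta+I(r_j)\bigr),
\]
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Let $x_{j+1}$ maximize $v$ on $\partial B_{r_j}(x_j)$. Put
\[
\omega_j=\omega(8r_j),\quad
d_j=\Bigl(1-\frac{v(x_j)}{r_j}\Bigr)_+,\quad
\delta_j=\delta(x_j),\quad
\eta_j=d_j+4\delta_j .
\]
Then $\eta_0\le5\eta\le1/10$. Suppose that $\eta_j\le1/10$. By \eqref{eq:decay} with $\rho_0=0$, we have $\mu_{x_j}'\ge1-\omega_j-\delta_j$ on $(0,r_j)$. Hence
\[
v(x_{j+1})\ge v(x_j)+(1-\omega_j-\delta_j)r_j .
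\]
This gives $d_{j+1}\le\frac12(d_j+\delta_j+\omega_j)$. Together with \eqref{eq:liploc}, it also gives $v(x_j)\le\frac23v(x_{j+1})$. Since $a>1$, \eqref{eq:decay} yields $\delta_{j+1}\le\omega_j+\frac23\delta_j$. Thus
\[
\eta_{j+1}\le\tfrac45\eta_j+5\omega_j\le\tfrac1{10},
\]
and the induction continues. Taking square roots and summing, we find
\begin{equation}\label{eq:sum}
\sum_{i\le j}\bigl(\sqrt{\eta_i}+\sqrt{\omega_i}\bigr)\le C\bigl(\sqrt\eta+I(r_j)\bigr).
\end{equation}

By \eqref{eq:liploc}, $|x_{i+1}|\ge2r_i(1-\eta_{i+1}-\omega_i)$. The vectors $x_i$ and $h=x_{i+1}-x_i$ have length at most $r_i$. By the parallelogram law,
\[
\Bigl|\frac{x_{i+1}}{r_{i+1}}-\frac{x_i}{r_i}\Bigr|^2
=\frac{|h-x_i|^2}{4r_i^2}
\le1-\frac{|x_{i+1}|^2}{4r_i^2}
\le2(\eta_{i+1}+\omega_i).
\]
The lemma now follows from \eqref{eq:sum}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:blow}]
By \eqref{eq:liploc}, the functions $v(r\,\cdot)/r$ are locally precompact as $r\to0$. Each limit $V$ is an entire solution with $V(0)=0$, so $b_V\ge0$. By \eqref{eq:nondeg}, applied at points of $\{v>0\}$ tending to $0$, we have $V\not\equiv0$.

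Let $V$ and $W$ be limits along sequences $\rho_k\to0$ and $\rho_i'\to0$. We claim that
\begin{equation}\label{eq:claim}
b_V(e)<\infty\quad\Longrightarrow\quad b_W(e)=0 .
\end{equation}
Taking $W=V$ in \eqref{eq:claim} shows that $b_V$ takes only the values $0$ and $+\infty$. Exchanging $V$ and $W$ then shows that $b_V=b_W$. By Theorem~\ref{thm:class}, $V=W=V_N$ for a nonempty closed set $N$, and the convergence follows.

To prove \eqref{eq:claim}, suppose that $b_V(e)<\infty$, and let $\zeta>0$ be small. Choose $T$ such that $V(te)\ge(1-\zeta)t$ for $t\ge T$. For large $k$, set $r_0=2T\rho_k$ and $y=r_0e/2$. Then
\[
\omega(8r_0)\le\zeta,\qquad
0<v(y)\le(1+\zeta)\frac{r_0}2,\qquad
v(r_0e)\ge(1-2\zeta)r_0 .
\]
Let $x_0$ maximize $v$ on $\partial B_{r_0/2}(y)$. Then $|x_0|\le r_0$ and $v(x_0)\ge(1-2\zeta)r_0$. The mean value of $\mu_y'$ on $(0,r_0/2)$ is at least $1-5\zeta$. Using \eqref{eq:decay} at a point $\rho_0$ where $\mu_y'\ge1-5\zeta$, we get $\delta(x_0)\le21\zeta$. By \eqref{eq:liploc}, $|x_0|\ge(1-3\zeta)r_0$, and so
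\[
|x_0-r_0e|^2=r_0^2-|x_0|^2\le6\zeta r_0^2 .
\]

Thus Lemma~\ref{lem:pers} applies with $\eta=21\zeta$, and $r_0$ can be taken arbitrarily small. Given $0<r\le r_*/2$, choose $j$ with $r_j\in[r,2r]$, and let $\zeta\to0$. By compactness, we obtain a number $s\in[r,2r]$ and a point $x$ with
\begin{equation}\label{eq:final}
v(x)\ge\bigl(1-CI(2r)\bigr)s,\qquad |x-se|\le CI(2r)\,s .
\end{equation}

Fix $t>0$, apply \eqref{eq:final} with $r=t\rho_i'$, and let $i\to\infty$. Since $I(r)\to0$ as $r\to0$, we find $t'\in[t,2t]$ with $W(t'e)\ge t'$. As $t$ is arbitrary, $b_W(e)\le0$. This proves \eqref{eq:claim}.

Finally, let $\omega\equiv0$. If $e\in N$, then \eqref{eq:final} gives $v(se)\ge s$ for some $s\in(0,r_*]$. By \eqref{eq:liploc}, $v(te)=t$ on $[0,s]$. Conversely, if $v(te)=t$ for small $t$, then $V_N(te)=t$ for all $t>0$, and so $e\in N$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fb}]
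Theorem~\ref{thm:blow} applies at each $z\in\Gamma(u)$, with the constant $\lambda(z)$ and with $\omega(r)=Cr^\alpha$.

(i) If $x\notin N_z^\circ$, then $V_{N_z}(x)>0$, so $u(z+rx)>0$ for small $r$. If $x$ is an interior point of $N_z^\circ$, then $u(z+rx)=0$ for small $r$. Otherwise \eqref{eq:nondeg} would give $\max_{\overline{B_\rho(x)}}V_{N_z}\ge\rho$ for all $\rho>0$. The boundary of the convex set $N_z^\circ$ is Lebesgue null, so the formula follows by dominated convergence. The cone $N_z^\circ$ lies in a half-space, and it has the full measure of that half-space in $B_1$ exactly when $N_z$ is a point.

(ii) For $e\in N_z$ we have $V_{N_z}(x)\ge x\cdot e$. Hence
\[
e\cdot(z'-z)\le o(|z'-z|)\qquad\text{as }\Gamma(u)\ni z'\to z .
\]
Suppose that $N_z$ contains $k$ linearly independent vectors. Approximating them, we find linearly independent $q_1,\dots,q_k\in\mathbb Q^n$ and $j,l\in\mathbb N$ such that
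\begin{gather*}
|\Pi h|\le j\max_i|q_i\cdot h|\qquad\text{for all }h\in\R^n,\\
q_i\cdot(z'-z)\le\frac{|z'-z|}{2j}\qquad\text{for all }i\text{ and all }z'\in\Gamma(u)\cap B_{1/l}(z).
\end{gather*}
Here $\Pi$ is the orthogonal projection onto the span of the $q_i$.

There are countably many choices of $(q_1,\dots,q_k,j,l)$. If $z$ and $z'$ share the same choice and $|z-z'|<1/l$, then $|\Pi(z-z')|\le\frac12|z-z'|$. So each class is locally contained in a Lipschitz graph over $\ker\Pi$. For the last assertion, note that $\dim\operatorname{span}N_z=1$ means $N_z=\{e\}$ or $N_z=\{e,-e\}$.
\end{proof}

\begin{remark}\label{rem:spiral}
Continuity of the coefficient does not suffice for uniqueness. Near the origin, let
\[
\ell(x)=x_1\cos\phi(|x|)+x_2\sin\phi(|x|),\qquad\phi(r)=\log\log(1/r).
\]
Then $|D\ell|\to1$ and $|x|\,|D^2\ell|\to0$ as $x\to0$. So $u=\tau\ell_+^\beta$ solves $\Delta_\infty u=\tilde\lambda(x)u^m$ with
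\[
\tilde\lambda=\lambda\Bigl(|D\ell|^4+\frac{\ell\,\Delta_\infty\ell}{\beta-1}\Bigr),\qquad\tilde\lambda(0)=\lambda,
\]
which is continuous and positive near $0$. For every unit vector $e$ in the $(x_1,x_2)$-plane, $\tau(x\cdot e)_+^\beta$ is a blow-up of $u$ at $0$.
\end{remark}

\section{Final comments and open questions}

Theorem~\ref{thm:blow} uses only the two inequalities \eqref{eq:pert}. It therefore covers the equations
\[
\Delta_\infty u=g(x,u,Du)\,u^m
\]
with $g$ H\"older continuous and bounded between two positive constants. Indeed, Lemma~\ref{lem:lip} shows that $v$ is Lipschitz near a free boundary point $z$. So $u$ and the gradients of its test functions decay like powers of $|x-z|$, and \eqref{eq:pert} holds with $\lambda=g(z,0,0)$ and a power $\omega$. Reaction terms depending on $x$, $u$ and $Du$ were proposed for study in \cite[Section~5]{CJ}.

The obstacle case $m=0$ is not covered by Theorems~\ref{thm:class} and~\ref{thm:blow}. There $a=\beta$ and $\theta=0$, and Theorem~\ref{thm:class} is false as stated: the solutions $\tau|x|^{4/3}+c$, $c\ge0$, all have $b\equiv0$. We do not know whether $b$ determines the solution when $m=0$ and the contact set is nonempty.

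Theorem~\ref{thm:reg} needs a one-sided bound. It gives the exponent $1/3$ for all entire solutions of \eqref{eq:main}, but the $C^{1,1/3}$ conjecture for arbitrary local solutions in dimensions $n\ge3$ remains open.

\begin{thebibliography}{99}

\bibitem{ALL} O. Alvarez, J.-M. Lasry and P.-L. Lions, \emph{Convex viscosity solutions and state constraints}, J. Math. Pures Appl. \textbf{76} (1997), 265--288.

\bibitem{ALT} D. J. Ara\'ujo, R. Leit\~ao and E. V. Teixeira, \emph{Infinity Laplacian equation with strong absorptions}, J. Funct. Anal. \textbf{270} (2016), 2249--2267.

\bibitem{Ar} G. Aronsson, \emph{Extension of functions satisfying Lipschitz conditions}, Ark. Mat. \textbf{6} (1967), 551--561.

\bibitem{BSS} F. Bonsante, A. Seppi and P. Smillie, \emph{Complete CMC hypersurfaces in Minkowski $(n+1)$-space}, arXiv:1912.05477.

\bibitem{Ca} L. A. Caffarelli, \emph{The obstacle problem revisited}, J. Fourier Anal. Appl. \textbf{4} (1998), 383--402.

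\bibitem{CJ1} Y. Chen and F. Jiang, \emph{Degeneracy set comparison principle and free boundary estimates for H\'enon-type infinity Laplace equations}, arXiv:2609.02612.

\bibitem{CJ} Y. Chen and F. Jiang, \emph{$(n-1)$-dimensional Hausdorff measure estimates for free boundaries of infinity Laplace equations}, arXiv:2611.31013.

\bibitem{Cr} M. G. Crandall, \emph{A visit with the $\infty$-Laplace equation}, Calculus of Variations and Nonlinear Partial Differential Equations, Lecture Notes in Math. 1927, Springer, 2008, 75--122.

\bibitem{CEG} M. G. Crandall, L. C. Evans and R. F. Gariepy, \emph{Optimal Lipschitz extensions and the infinity Laplacian}, Calc. Var. Partial Differential Equations \textbf{13} (2001), 123--139.

\bibitem{CGW} M. G. Crandall, G. Gunnarsson and P. Wang, \emph{Uniqueness of $\infty$-harmonic functions and the eikonal equation}, Comm. Partial Differential Equations \textbf{32} (2007), 1587--1615.

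\bibitem{CIL} M. G. Crandall, H. Ishii and P.-L. Lions, \emph{User's guide to viscosity solutions of second order partial differential equations}, Bull. Amer. Math. Soc. \textbf{27} (1992), 1--67.

\bibitem{CF} G. Crasta and I. Fragal\`a, \emph{On the Dirichlet and Serrin problems for the inhomogeneous infinity Laplacian in convex domains: regularity and geometric results}, Arch. Ration. Mech. Anal. \textbf{218} (2015), 1577--1607.

\bibitem{DT} N. M. L. Diehl and R. Teymurazyan, \emph{Reaction-diffusion equations for the infinity Laplacian}, Nonlinear Anal. \textbf{199} (2020), 111956.

\bibitem{EFW} S. Eberle, A. Figalli and G. S. Weiss, \emph{Complete classification of global solutions to the obstacle problem}, Ann. of Math. \textbf{201} (2025), 167--224.

\bibitem{ESa} L. C. Evans and O. Savin, \emph{$C^{1,\alpha}$ regularity for infinity harmonic functions in two dimensions}, Calc. Var. Partial Differential Equations \textbf{32} (2008), 325--347.

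\bibitem{ESm} L. C. Evans and C. K. Smart, \emph{Everywhere differentiability of infinity harmonic functions}, Calc. Var. Partial Differential Equations \textbf{42} (2011), 289--299.

\bibitem{Je} R. Jensen, \emph{Uniqueness of Lipschitz extensions: minimizing the sup norm of the gradient}, Arch. Ration. Mech. Anal. \textbf{123} (1993), 51--74.

\bibitem{LW} G. Lu and P. Wang, \emph{Inhomogeneous infinity Laplace equation}, Adv. Math. \textbf{217} (2008), 1838--1868.

\bibitem{OA} OpenAI, \emph{Uniform interior $C^{1,\alpha}$ estimates for infinity-harmonic functions}, preprint, October 2026, \url{https://github.com/openai/math}.

\bibitem{RTU} J. D. Rossi, E. V. Teixeira and J. M. Urbano, \emph{Optimal regularity at the free boundary for the infinity obstacle problem}, Interfaces Free Bound. \textbf{17} (2015), 381--398.

\bibitem{Sa} O. Savin, \emph{$C^1$ regularity for infinity harmonic functions in two dimensions}, Arch. Ration. Mech. Anal. \textbf{176} (2005), 351--361.

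\bibitem{Xu} K. Xu, \emph{Infinity-harmonic functions and inverse mean curvature flow clusters}, arXiv:2607.06698.

\end{thebibliography}

\end{document}
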